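\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\hfill$\Box$\medskip}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The nilpotency class of $n$-Engel Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is an absolute constant $C$ such that $n$-Engel Lie algebras
of characteristic zero have class at most $2^{2^{n^{C}}}$. The same bound holds
in every prime characteristic $p$ which exceeds it, and for locally nilpotent
$n$-Engel $p$-groups. The proof combines the representation theory of the
symmetric group with a bound for the nilpotent ideals of the even part of an
Engel Lie superalgebra, and with a quantitative form of Kostrikin's theory of
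sandwiches.
\end{abstract}

\section{Introduction}

An $n$-Engel Lie algebra is one in which $\ad(x)^{n}=0$ for every element $x$.
Apart from a few small characteristics, 4-Engel Lie algebras have class at most
7 (Traustason \cite{T93}). Vaughan-Lee \cite{VL24} showed by computer that
5-Engel Lie algebras have class at most 11 in characteristic zero and in
characteristic $p>7$. We obtain a bound on the class, and on the exceptional
primes, for every $n$.

\begin{theorem}
\label{main}There is an absolute constant $C$ such that, with
\[
N(n)=2^{2^{n^{C}}},
\]
every $n$-Engel Lie algebra of characteristic zero or of characteristic
$p>N(n)$ is nilpotent of class at most $N(n)$.
\end{theorem}

The existence of some bound is a theorem of Zel'manov \cite{Z}, and Traustason
\cite{T98} gave a constructive version. Zel'manov's argument, as presented in
\cite{VL25}, climbs a chain of ideals supplied by Kostrikin's work \cite{K90},
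and each step costs several exponentials. The bound of Adian and Razborov
\cite{AR} for the length of this chain is itself obtained by iterating a tower
function. The bounds of Vaughan-Lee and Zel'manov \cite{VLZ} for finitely
generated algebras are towers whose height grows with $n$. As far as we know, no
bound by a tower of fixed height was available, even for two generators.

Adian and Repin \cite{ARep} showed that the class grows at least exponentially
with $n$. We have not been able to decide whether a single exponential is also
an upper bound. Some restriction on $p$ is needed, because of Razmyslov's
non-nilpotent $(p-2)$-Engel Lie algebras \cite{R}, but we leave the range
$n+2<p\leq N(n)$ open. We do not compute $C$, and for $n\leq5$ the results quoted
above are of course much sharper.

Theorem \ref{main} has the following consequence for groups.

\begin{theorem}
\label{groups}Let $G$ be a locally nilpotent $n$-Engel group which is either
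torsion free or a $p$-group with $p>N(n)$. Then $G$ is nilpotent of class at most
$N(n)$.
\end{theorem}

The use of long rows and columns of Young diagrams, and the reduction to the even
part of a $\mathbb{Z}_{2}$-graded algebra, are Zel'manov's ideas \cite{Z}. As in
\cite{VL24}, we express them using a Grassmann algebra. Section 5 follows the
general plan of Kostrikin \cite{K81}, \cite{K90}, made effective in \cite{AR},
which passes from sandwiches to thick pairs and thick sandwiches. What we need
from it is that polynomially many steps suffice. The main new ingredient is Lemma
\ref{key}, which allows us to pay for each step by raising the current bound to
a power, instead of exponentiating it. The one substantial result on Engel
conditions which we quote is the theorem of Zel'manov and Kostrikin on sandwich
algebras \cite{ZK}, and we only need it for ten generators.

\section{Lie superalgebras}

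Our induction requires a statement about arbitrary representations. Theorem
\ref{main} follows from it on taking the adjoint representation.

\begin{theorem}
\label{assoc}Let $F$ be a field of characteristic zero or of characteristic
$p>N(n)$. Let $L$ be a Lie subalgebra of an associative $F$-algebra, and suppose
that $x^{n}=0$ for all $x\in L$. Then every product of $N(n)$ elements of $L$ is
zero.
\end{theorem}

This is clear for $n=1$. From now on $n\geq2$, we assume the theorem for $n-1$,
and we set
\[
N=N(n),\qquad M=nN(n-1),\qquad q=2n,\qquad r=2nq.
\]
We will show that products of length $M^{2^{n^{O(1)}}}$ vanish. All implied
constants are absolute and independent of $C$. Since $n^{C}-(n-1)^{C}\geq
n^{C-1}$, this length is at most $N$ when $C$ is a large enough integer. The
symmetric groups which we use have degree at most this length, so their group
algebras over $F$ are semisimple.

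Let $A$ be the free associative algebra with 1 on $x_{1},\ldots,x_{N}$, factored
by all words of length greater than $N$ and by all sums $\sum_{\sigma\in\Sym(n)}
z_{1\sigma}\cdots z_{n\sigma}$ in which the $z_{i}$ are Lie elements. Let $L$ be
the Lie subalgebra generated by the $x_{i}$. The relations are homogeneous, so
it is enough to show that $x_{1}\cdots x_{N}=0$ in $A$.

Let $\Lambda=\Lambda_{0}\oplus\Lambda_{1}$ be the Grassmann algebra with 1 on
countably many generators, and set
\[
B=A\otimes\Lambda,\qquad K=L\otimes\Lambda=K_{0}\oplus K_{1},
\]
with the grading inherited from $\Lambda$. Under the supercommutator $[a\otimes
g,b\otimes h]=[a,b]\otimes gh$ the space $K$ is a Lie superalgebra. The word
homogeneous, applied to elements of $B$, means even or odd. Lie products are
left-normed, and $[y,{}_{m}x]$ stands for $[y,x,\ldots,x]$ with $m$ entries $x$.
For homogeneous $z_{i}\in K$ we have
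\begin{equation}
\sum_{\sigma\in\Sym(n)}\pm z_{1\sigma}\cdots z_{n\sigma}=0, \label{engel}
\end{equation}
the sign being that of the permutation induced on the odd entries. As $L$ is
$q$-Engel, the operators $\ad z$ on $K$ satisfy the corresponding identity of
degree $q$.

Let $I$ be a graded subalgebra of $K$, and let $U(I)$ be the associative
subalgebra of $B$ generated by $I$ and 1. By (\ref{engel}), a product of $n$
elements of $I$ is a linear combination of products of $n-1$ elements of $I$,
one of which lies in $[I,I]$. So $U(I)$ is spanned by products of fewer than $n$
elements of $I$. In the same way, the ideal of $I$ generated by a graded subspace
$X$ is spanned by the elements $[x,z_{1},\ldots,z_{j}]$ with $x\in X$, $z_{i}\in
I$ and $j<q$.

For a homogeneous element or graded subspace $X$ of $K$, let $\iota(X)$ be the
least $k\geq1$ with $(BXB)^{k}=0$. Our aim is to bound $\iota(K)$. Note that
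$\iota(a+b)\leq\iota(a)+\iota(b)$ and $\iota([a,b])\leq\iota(a)$. If $I$ is a term
of the derived series of $K$ then $BI=IB$, and so, as in Higgins \cite{H},
\begin{equation}
\iota(I)\leq n\,\iota([I,I]). \label{higgins}
\end{equation}

Finally, $K_{0}$ is an ordinary $q$-Engel Lie algebra of class at most $N$. By the
Baker--Campbell--Hausdorff formula the automorphisms $\exp(\ad x)$, $x\in K_{0}$,
form a group $\Gamma$. We call the elements $a^{g}$ ($g\in\Gamma$) the
\emph{conjugates} of $a$. Since $\exp(t\ad x)$ has degree less than $q$ in $t$,
interpolation shows that for $a,x\in K_{0}$
\begin{equation}
\lbrack a,x]\text{ is a linear combination of }q\text{ conjugates of }a.
\label{conj}
\end{equation}

\section{Representation theory of the symmetric group}

By a \emph{word of rank} $d$ we mean a Lie product $\varphi(z_{1},\ldots,z_{d})$ in
which each variable occurs once, any other entries being fixed elements of
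$K_{0}$. Its \emph{values} are obtained by substituting homogeneous elements, and
the parity of a value is the sum of the parities of the arguments.

\begin{lemma}
\label{young}Let $I$ be a graded $\Lambda$-submodule of $K$, and let $k\geq2$.

\begin{enumerate}
\item If $\iota(z)\leq k$ for all homogeneous $z\in I$, then $\iota(I)\leq k^{2}$.

\item Let $\varphi$ be a word of rank $d$, and fix a parity. If $\iota(v)\leq k$
for all values $v$ of $\varphi$ on $I$ of that parity, then $\iota(v)\leq
k^{2^{d}}$ for every linear combination $v$ of these values.
\end{enumerate}
\end{lemma}

\begin{proof}
For a finite set $S$ let $e_{S}^{+}$ and $e_{S}^{-}$ be the idempotents of
$F\Sym(S)$ belonging to the trivial and sign representations. A Young diagram with
$l^{2}$ boxes has a row or a column of length at least $l$. So the elements
$e_{S}^{\pm}$ with $|S|=l$ generate $F\Sym(l^{2})$ as an ideal (see \cite{JK}).
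They are permuted by conjugation, and hence their images span any
$F\Sym(l^{2})$-module.

Let $s=k^{2^{d}}$ and $W=(I^{\otimes d})^{\otimes s}$, with tensor products over
$F$. There are $d$ commuting actions of $\Sym(s)$ on $W$. The $i$-th action
permutes the $i$-th factors of the $s$ blocks, with a change of sign whenever two
odd elements pass each other. Apply the remark above to the first action,
obtaining subsets of size $s^{1/2}$, then to the second action on each of these
subsets, and so on. We find that $W$ is spanned by vectors $w$ for which there
are a set $S$ of size $k$ and signs $\varepsilon_{1},\ldots,\varepsilon_{d}$ such
that $w$ is fixed by $e_{S}^{\varepsilon_{i}}$ in the $i$-th action for every $i$.
We call such a vector \emph{special, of sign} $\varepsilon_{1}\cdots
\varepsilon_{d}$.

Fix $a_{1},\ldots,a_{s}\in A$, and define a linear map $\Phi:W\rightarrow B$ by
\[
\Phi(t_{1}\otimes\cdots\otimes t_{s})=\varphi(t_{1})a_{1}\cdots\varphi(t_{s})a_{s}
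\qquad(t_{j}\in I^{\otimes d}).
\]
Let $\varepsilon$ be $+$ or $-$ according as the parity in (2) is even or odd. We
claim that $\Phi(w)=0$ if $w$ is special of sign $\varepsilon$. We may suppose
that $w$ is obtained by applying the $d$ idempotents to a pure tensor with
homogeneous entries $z_{ij}$ ($i\leq d$, $j\leq s$). Set
\[
Z_{i}=\sum_{j\in S}\theta_{ij}z_{ij}\in I,
\]
where each $\theta_{ij}$ is a new generator of $\Lambda$ or a product of two new
generators, chosen so that $Z_{i}$ is even if $\varepsilon_{i}=+$ and odd if
$\varepsilon_{i}=-$. Then $\varphi(Z_{1},\ldots,Z_{d})$ has the given parity. So the
product defining $\Phi$ vanishes when this value is put in the $k$ positions of
$S$, the other positions keeping their entries. On expansion the terms with a
repeated $\theta_{ij}$ disappear, and the remaining terms add up to
$\pm(k!)^{d}(\prod\theta_{ij})\Phi(w)$. This proves the claim.

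In (1) we have $d=1$, and the claim applies to both signs. So $\Phi=0$, as
required. In (2) write $v=\varphi(t)$ with $t\in I^{\otimes d}$ of the given
parity. Then $t^{\otimes s}$ is fixed by $e=e_{\{1,\ldots,s\}}^{\varepsilon}$ in
the diagonal action, which permutes whole blocks. Write $t^{\otimes s}$ as a sum
of special vectors and apply $e$. A special vector of sign $-\varepsilon$ is
killed by $e$, since a diagonal transposition in $S$ multiplies it by
$-\varepsilon$. A special vector of sign $\varepsilon$ is sent to a linear
combination of special vectors of sign $\varepsilon$. Hence
$va_{1}\cdots va_{s}=\Phi(t^{\otimes s})=0$.
\end{proof}

\begin{lemma}
\label{chain}Let $Y\subseteq K_{0}$ and $\kappa\geq2$, and suppose that
$\iota([u,y_{1},\ldots,y_{k}])\leq\kappa$ for all homogeneous $u\in K$ and all
$y_{i}\in Y$. Let $K=I^{(0)}\geq I^{(1)}\geq\cdots$ be graded $\Lambda$-submodules
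such that, for each $j$,

\begin{enumerate}
\item $I^{(j+1)}$ is spanned by the values on $I^{(j)}$ of at most $D$ words of
rank at most $q$;

\item if such a value is odd, or has only even arguments, then it is a linear
combination of at most $D$ elements $[u,y]$, where $y\in Y$ and $u\in I^{(j)}$ has
the parity of the value.
\end{enumerate}

\noindent Then $\iota(I^{(2k)})\leq(D^{2}\kappa)^{2^{2qk+1}}$.
\end{lemma}

\begin{proof}
Let $\kappa_{0}=\kappa$ and $\kappa_{j+1}=D(D\kappa_{j})^{2^{q}}$, so that
$\kappa_{j}\leq(D^{2}\kappa)^{2^{qj}}$. We show by induction on $j$ that
\[
\iota([u,y_{1},\ldots,y_{l}])\leq\kappa_{j}\qquad(u\in I^{(j)},\ y_{i}\in Y,\ l\geq0)
\]
if $u$ is odd and $l\geq k-j$, or if $u$ is even and $l\geq\min(k,2k-j)$. The cases
with $l\geq k$ hold by hypothesis. These include $j=0$, and the even case for
$j\leq k$.

For the remaining cases of the step from $j$ to $j+1$, first let $u$ be a value of
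one of the words. If condition (2) applies to $u$, then induction gives the bound
$D\kappa_{j}$. Otherwise $u$ is even, $j\geq k$, and $u$ has an odd argument $z\in
I^{(j)}$. Then $\iota(u)\leq\iota(z)\leq\kappa_{j}$. Now apply Lemma \ref{young}(2)
to $[\varphi,y_{1},\ldots,y_{l}]$ for each of the words $\varphi$, and add. This
gives the bound $\kappa_{j+1}$ for general $u$.

So $\iota(u)\leq\kappa_{2k}$ for all homogeneous $u\in I^{(2k)}$, and Lemma
\ref{young}(1) completes the proof.
\end{proof}

\section{Ideals of the even part}

The induction hypothesis is used only in the following lemma. Powers here denote
spans of associative products.

\begin{lemma}
\label{sub}Let $I$ be a graded subalgebra of $K$ and let $J$ be a graded ideal of
$I$. Then $(JU(I))^{M}\leq JU(J)$.
\end{lemma}

\begin{proof}
The algebra $J$ acts by left multiplication on $V=(U(J)+IU(J))/U(J)$. Apply
(\ref{engel}) to $y_{1},\ldots,y_{n-1}\in J$ and $z\in I$. Moving $z$ to the right
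hand end of a term changes that term by an element of $U(J)$, and so
\[
n\sum_{\sigma\in\Sym(n-1)}\pm y_{1\sigma}\cdots y_{(n-1)\sigma}z\in U(J).
\]
Thus the action on $V$ satisfies (\ref{engel}) with $n-1$ in place of $n$. Tensor
with a second Grassmann algebra, and apply Theorem \ref{assoc} for $n-1$ to the
even part. We obtain $J^{M_{0}}V=0$, where $M_{0}=N(n-1)$. So $J^{M_{0}}I\leq U(J)$,
and by induction $J^{jM_{0}}I^{j}\leq U(J)$ for all $j$. Since $U(I)$ is the sum of
the $I^{j}$ with $j<n$, it follows that $(JU(I))^{M}=J^{M}U(I)\leq JU(J)$.
\end{proof}

Roughly speaking, the next lemma says that if an ideal of $K_{0}$ acts nilpotently
on $K$, then modulo a nilpotent ideal of $K$ it does so with index at most $r$.

\begin{lemma}
\label{key}Let $Y$ be a $\Gamma$-invariant subset of $K_{0}$ and let $\kappa\geq2$.
Suppose that $\iota([u,y_{1},\ldots,y_{k}])\leq\kappa$ for all homogeneous $u\in K$
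and all $y_{i}\in Y$. Then, for all such $u$ and $y_{i}$,
\[
\iota([u,y_{1},\ldots,y_{r}])\leq(M\kappa)^{2^{O(nk)}}.
\]
\end{lemma}

\begin{proof}
Fix $x=[u,y_{1},\ldots,y_{r}]$. For a subspace $X$ of $B$ let $X\Delta$ be the sum
of the spaces $[X,y_{i}]$, $1\leq i\leq r$. Set $I^{(0)}=K$, and let $I^{(j+1)}$ be
the ideal of $I^{(j)}$ generated by $I^{(j)}\Delta^{q}$. Each $I^{(j)}$ is a graded
subalgebra and a $\Lambda$-submodule, and $I^{(j)}\Delta\leq I^{(j)}$.

We first check the conditions of Lemma \ref{chain} with $D=n^{O(n)}$. The space
$I^{(j+1)}$ is spanned by the values on $I^{(j)}$ of the $qr^{q}$ words
\[
v=[z_{0},y_{i_{1}},\ldots,y_{i_{q}},z_{1},\ldots,z_{l}]\qquad(0\leq l<q).
\]
Regard the entries of $v$ for the moment as distinct free generators, of the
appropriate parities, of a free Lie superalgebra $X=X_{0}\oplus X_{1}$. Let $J$ be
the ideal of $X_{0}$ generated by the entries $y$. Then $P_{0}=X_{0}+[X_{1},J]$ is a
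subalgebra. Consider the usual filtration
\[
P_{-1}=X,\qquad P_{i+1}=\{a\in P_{i}:[a,X]\leq P_{i}\}\quad(i\geq0),
\]
which satisfies $[P_{i},P_{h}]\leq P_{i+h}$. Since $[J,X]\leq J+[X_{1},J]$ we have
$J\leq P_{1}$, and hence $v\in P_{q-1-l}\leq P_{0}$. So if $v$ is odd then
$v\in\lbrack X_{1},J]$. Taking multilinear components, $v$ is a linear combination
of at most $(2q)!$ elements
\[
\lbrack u^{\prime},[y_{i},w_{1},\ldots,w_{h}]]\qquad(h<2q),
\]
where the $w$'s are even Lie products of the entries and $u^{\prime}$ is a Lie
product involving some $z$. If all the $z$'s are even then the Jacobi identity
gives an expression of the same form directly, on moving $y_{i_{q}}$ to the right.
Back in $K$ we have $u^{\prime}\in I^{(j)}$, and by (\ref{conj}) the second entry is
a linear combination of $q^{h}$ elements of $Y$. So Lemma \ref{chain} gives
\begin{equation}
\iota(I^{(2k)})\leq\kappa^{2^{O(nk)}}. \label{bottom}
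\end{equation}

Now let $R=BxB$ and $c_{j}=(4M)^{j}$. We claim that
\[
R^{c_{j}}\leq I^{(j)}U(I^{(j)}).
\]
This is clear for $j=0$. Assume it for $j$, and write $I=I^{(j)}$,
$I^{\prime}=I^{(j+1)}$ and $Q=R^{c_{j}}$. Let $W=I^{\prime}U(I)$, an ideal of $U(I)$.
When $nq$ derivations are applied to a product of fewer than $n$ factors, in each
resulting term some factor receives at least $q$ of them. Hence $Q\Delta^{nq}\leq
W$. Let $Q^{\prime}\leq Q$ be the ideal of $B$ generated by $Q\Delta^{nq}$. As $Q$
is an ideal of $B$ contained in $U(I)$, we have $QQ^{\prime}Q\leq W$.

Any product of $nq$ of the derivations $\ad y_{i}$ is zero on $Q/Q^{\prime}$. Left
multiplication by $x$ is obtained from left multiplication by $u$ by taking
$r=2nq$ successive commutators with these derivations. So it too is zero on
$Q/Q^{\prime}$, and $RQ\leq Q^{\prime}$. Therefore $R^{3c_{j}+1}\leq W$, and Lemma
\ref{sub} gives $R^{4Mc_{j}}\leq W^{M}\leq I^{\prime}U(I^{\prime})$. This proves the
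claim.

It follows that $\iota(x)\leq(4M)^{2k}\iota(I^{(2k)})$, and we apply (\ref{bottom}).
\end{proof}

We call a sequence $T_{0}\subseteq T_{1}\subseteq\cdots$ of subsets of $K_{0}$
\emph{radical} if the following hold for all $i$.

\begin{enumerate}
\item[(T1)] $T_{i}$ contains 0 and is invariant under scalars and under $\Gamma$.

\item[(T2)] If $a,b\in T_{i}$ then $a+b\in T_{i+1}$.

\item[(T3)] If $[a,a^{g}]\in T_{i}$ for all $g\in\Gamma$ then $a\in T_{i+1}$.
\end{enumerate}

For $a\in K_{0}$ let $\lambda(a)$ be the maximum of
$\iota([u,a^{g_{1}},\ldots,a^{g_{r}}])$ over all homogeneous $u\in K$ and all
$g_{i}\in\Gamma$.

\begin{lemma}
\label{radical}There is an integer $E\leq2^{n^{O(1)}}$ such that the sets
\[
T_{i}=\{a\in K_{0}:\lambda(a)\leq M^{E^{2i}}\}
\]
form a radical sequence, and such that $\iota([u,a_{1},\ldots,a_{r}])\leq
M^{E^{2i+1}}$ for all homogeneous $u\in K$ and all $a_{1},\ldots,a_{r}\in T_{i}$.
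\end{lemma}

\begin{proof}
Consider a product $[u,w_{1},\ldots,w_{k}]$ with $w_{j}\in K_{0}$ and $k\leq r^{2}$, in
which $r$ of the $w_{j}$ lie in a $\Gamma$-invariant set $X$. Move these entries to
the left using the Jacobi identity and (\ref{conj}). This \emph{collection} writes
the product as a linear combination of at most $(q+1)^{kr}$ products beginning
$[u,x_{1},\ldots,x_{r}]$ with $x_{j}\in X$. Let $D=(q!\,q^{2})^{r}(q+1)^{r^{3}}$.
Choose $E\leq2^{n^{O(1)}}$, with $E>r$, so that for all $\kappa\geq M$ and $k\leq
r^{2}$ Lemma \ref{key} turns the bound $D\kappa$ into the bound $\kappa^{E}$.

Set $\kappa=M^{E^{2i}}$. Let $a_{1},\ldots,a_{r}\in T_{i}$, and let $Y$ be the set of
their conjugates. Among $r^{2}$ elements of $Y$ there are $r$ conjugates of a single
$a_{j}$. So by collection and Lemma \ref{key} we have
$\iota([u,a_{1},\ldots,a_{r}])\leq\kappa^{E}$, which is the last assertion.

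Property (T1) is clear. If $a,b\in T_{i}$, then expansion gives $\lambda(a+b)\leq
2^{r}\kappa^{E}\leq\kappa^{E^{2}}$, which is (T2). For (T3), let $Y$ be the set of
conjugates of $a$. Then $[y,y^{\prime}]\in T_{i}$ for all $y,y^{\prime}\in Y$. By the
linearized $q$-Engel identity, a product of $q$ operators $\ad y$ ($y\in Y$) is a
linear combination of at most $q!\,q^{2}$ shorter products, each with a factor
$\ad[y,y^{\prime}]$. Apply this to $r$ consecutive blocks and collect. We obtain
$\iota([u,y_{1},\ldots,y_{qr}])\leq D\kappa^{E}$ for all $y_{j}\in Y$, and Lemma
\ref{key} gives $\lambda(a)\leq\kappa^{E^{2}}$.
\end{proof}

\section{Sandwiches}

This section concerns only the ordinary Lie algebra $K_{0}$.

\begin{proposition}
\label{steps}There is an integer $\rho\leq q^{O(1)}$ such that $T_{\rho}=K_{0}$ for
every radical sequence.
\end{proposition}

We write $a\equiv0$ \emph{at level} $i$ if $a\in T_{i}$, and $a\equiv b$ if
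$a-b\equiv0$. We usually suppress the level, with the following convention. To say
that one family of congruences \emph{implies} another means that there is
$t\leq q^{O(1)}$, independent of $i$ and of the radical sequence, such that if
the first family holds at level $i$ then the second holds at level $i+t$. The
increments add when implications are composed. Every induction below has $O(q)$
steps, with a uniform bound on the increment at each step, and so is again an
implication in this sense.

By (T2), taking a linear combination of $2^{t}$ elements raises the level by at
most $t$. By (\ref{conj}), $a\equiv0$ implies $[a,x]\equiv0$. More generally,
suppose that in a free Lie algebra on at most $\delta$ generators an element $f$ of
weight at most $\delta$ lies in the ideal generated by elements $f_{j}$, all these
elements being homogeneous in weight. Then $f$ is a linear combination of at most
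$\delta^{\delta}$ products $[f_{j},x_{1},\ldots,x_{l}]$ with $l\leq\delta$. So if
$\delta\leq q^{O(1)}$ then, under any substitution in $K_{0}$, the congruences
$f_{j}\equiv0$ imply $f\equiv0$. We call this a \emph{formal} consequence.

An element $b$ is a \emph{sandwich} if $[z,b,b]=0$ for all $z$. Expanding
$[u,[z,b,b]]$ shows that then $[u,b,z,b]=0$ as well. Zel'manov and Kostrikin
\cite{ZK} proved that a Lie algebra generated by finitely many sandwiches is
nilpotent. Apply this to the universal Lie algebra over $\mathbb{Q}$ generated by ten
sandwiches. We obtain an absolute constant $\omega\geq29$ such that all Lie
products of weight $\omega$ in ten sandwiches vanish. Only finitely many
denominators are involved, so this also holds over $F$ if $C$ is large enough.

Our supply of sandwiches comes from the following result of Kostrikin (see
\cite{K90}), for which we include a proof.

\begin{lemma}
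\label{sand}In an $m$-Engel Lie algebra over $F$, where $2\leq m\leq q$, every
element $b=[y,{}_{m-1}x]$ is a sandwich.
\end{lemma}

\begin{proof}
It is enough to show that $[z,b,b]=0$ in the free $m$-Engel Lie algebra $R$ of class
at most $2m+1$ on $x,y,z$. Using a Jordan basis, make $R$ into an
$\mathfrak{sl}_{2}$-module with raising operator $e=\ad x$. Its weights lare at most
$m-1$ in absolute value. The modules below have weights at most $3(m-1)$, so they
are completely reducible in our characteristics, as in characteristic zero.

The Lie product is an element of $\mathrm{Hom}(R\otimes R,R)$ killed by $e$. So it is
a sum of components $\beta_{j}$ of weights $j\geq0$, and $\beta_{0}$ is
$\mathfrak{sl}_{2}$-invariant. Let $Z$ be the sum of the $m$-dimensional irreducible
summands of $R$, and let $\phi_{u}:Z\rightarrow R$ be the map $v\mapsto\beta_{0}(v,u)$.
Then $u\mapsto\phi_{u}$ is a module homomorphism $R\rightarrow\mathrm{Hom}(Z,R)$.
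Linearize the Engel identity once, and take the component of lowest weight when $u$
is a weight vector. This gives
\[
\sum_{i=0}^{m-1}e^{m-1-i}\phi_{u}e^{i}=0.
\]
For $v$ in a basis of $Z$ as a free $F[e]/(e^{m})$-module, and $0\leq j<m$, define
$\psi(e^{j}v)=-\sum_{i<j}e^{j-1-i}\phi_{u}e^{i}v$. The displayed relation shows that
$\phi_{u}=e\psi-\psi e$. So the $\phi_{u}$ form a submodule of $\mathrm{Hom}(Z,R)$
contained in the image of the raising operator, and such a submodule is zero.

Now $b\in Z$ has weight $m-1$. As $\beta_{0}(b,z)=0$, all components of $[z,b]$ have
positive weight. So all components of $[z,b,b]$ have weight greater than $m-1$, and
they vanish.
\end{proof}

\subsection{Thickness}

For $a,b\in K_{0}$ and $j\geq-1$ we write $d(a,b)\geq j$ if
\[
\lbrack a,z_{1},\ldots,z_{s},b]\equiv0\quad\text{for all }0\leq s\leq j\text{ and all }
z_{i}\in K_{0}.
\]
The condition is empty for $j=-1$, and we only use $j=O(q)$. If $[z,b,b]\equiv0$ for
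all $z$ then $d(b,b)\geq2$. The following are formal consequences.

\begin{enumerate}
\item[(D1)] Suppose that $d(a,b)\geq j$. Then
$[[a,z_{1},\ldots,z_{s}],[b,z_{1}^{\prime},\ldots,z_{t}^{\prime}]]\equiv0$ for $s+t\leq
j$, so that $d(b,a)\geq j$. Moreover
\[
\lbrack a,z_{1},\ldots,z_{j+1},b]\equiv(-1)^{j}[b,z_{j+1},\ldots,z_{1},a].
\]

\item[(D2)] If $d(a,c)\geq i$ and $d(b,c)\geq j$, with $i+j\geq-1$, then
$d([a,b],c)\geq i+j$.

\item[(D3)] If $d(a,a)\geq j$ and $d(b,b)\geq j$, with $j\geq2$, then
$d([a,b],[a,b])\geq2j-2$.
\end{enumerate}

For (D1), move the entries across one at a time using
$[u,[v,z]]=[u,v,z]-[u,z,v]$. For (D2), expand $[a,b,z_{1},\ldots,z_{s}]$ as a sum of
terms $[a^{\prime},b^{\prime}]$ in which $a$ has received $s_{1}$ of the $z$'s and $b$
has received $s_{2}$, with $s_{1}+s_{2}\leq i+j$. If $s_{1}\leq i$ and $s_{2}\leq j$
then $[a^{\prime},c]\equiv\lbrack b^{\prime},c]\equiv0$. If $s_{2}>j$ then $s_{1}<i$,
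and we treat $b^{\prime}$ as one more entry $z$. The case $s_{1}>i$ is similar. For
(D3), rules (D1) and (D2) give $d(a,[a,b])\geq j-1$ and $d(b,[a,b])\geq j-1$, and we
apply (D2) again.

We write $a\perp b$ if $[a,b^{g}]\equiv0$ for all $g\in\Gamma$. This relation is
symmetric, and it is implied by $d(a,b)\geq q$ because every $g\in\Gamma$ is a single
exponential. Property (T3) says that $a\perp a$ implies $a\equiv0$.

\begin{lemma}
\label{thick}The condition $d(a,a)\geq3$ implies $a\equiv0$, and the condition
$d(a,b)\geq5$ implies $a\perp b$.
\end{lemma}

\begin{proof}
We show that $d(a,a)\geq j$ implies $a\equiv0$ by downward induction from $j=q$, where
it is clear, to $j=3$. If $d(a,a)\geq j$ then $a^{\prime}=[a,a^{g}]$ satisfies
$d(a^{\prime},a^{\prime})\geq2j-2\geq j+1$. So $a^{\prime}\equiv0$ for all $g$, and
$a\equiv0$.

Next suppose that $d(a,b)\geq j\geq5$, and let $v=[a,z_{1},\ldots,z_{j+1},b]$. By (D1)
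we have $v\equiv\lbrack w,a]$ for some $w$, and so $d(b,v)\geq j-1$. As $v$ has the
form $[w^{\prime},b]$, this gives $d(v,v)\geq j-2\geq3$. So $v\equiv0$, and
$d(a,b)\geq j+1$. After at most $q$ such steps we have $a\perp b$.
\end{proof}

\begin{lemma}
\label{colon}There is an integer $t\leq q^{O(1)}$ such that, for any $u\in K_{0}$ and
$i_{0}\geq0$, the sets
\[
T_{i}^{\prime}=\{a:a\perp u\text{ at level }i_{0}+ti\}
\]
form a radical sequence.
\end{lemma}

\begin{proof}
Only (T3) needs checking. Suppose that $[a,a^{g}]\perp u$ for all $g$. Let
$v=[a,u^{h}]$ and $v^{\prime}=[v,v^{g}]$. By (\ref{conj}), $v^{\prime}$ is a linear
combination of $q^{2}$ elements $[a^{g_{1}},a^{g_{2}}]$, so $v^{\prime}\perp u$. It is
also a linear combination of $q^{2}$ conjugates of $u$, so $v^{\prime}\perp
v^{\prime}$. Hence $v^{\prime}\equiv0$ for all $g$, and so $v\equiv0$. Thus $a\perp u$.
\end{proof}

\subsection{Ten sandwiches}

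Call a tuple $(y_{1},\ldots,y_{10})$ \emph{null} if $u\equiv0$ for every Lie product $u$
of conjugates $y_{1}^{g_{1}},\ldots,y_{10}^{g_{10}}$, each taken once, in any order and
with any bracketing. Define
\begin{align*}
c_{0}  &  =b_{1}, & c_{1}  &  =[c_{0},b_{2},b_{3},b_{4},c_{0}],\\
c_{2}  &  =[c_{1},b_{5},b_{6},b_{7},c_{1}], & c_{3}  &  =[c_{2},b_{8},b_{9},b_{10},c_{2}].
\end{align*}
Let $f_{i}(b_{1},\ldots,b_{10})$ be the result of interchanging $b_{1}$ and $b_{i}$ in
$c_{3}$. It has weight 29, and contains $b_{i}$ eight times.

\begin{lemma}
\label{ten}If $d(b_{i},b_{i})\geq2$ for $1\leq i\leq10$, then the elements
$y_{i}=f_{i}(b_{1},\ldots,b_{10})$ form a null tuple.
\end{lemma}

\begin{proof}
Let $u$ be a product as in the definition. For each $i$ it is a linear combination of
at most $q^{9}$ conjugates of $y_{i}$. We show that $w\perp u$ for every left-normed
product $w$ of the $b_{i}$, by downward induction on the weight from $\omega$ to 29.
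In weight $\omega$ the congruence $w\equiv0$ is a formal consequence of the hypothesis.

Let $w=[w^{\prime},b_{i}]$, and suppose that $[w,b_{l}]\perp u$ for all $l$. We work in
the radical sequence $T^{\prime}$ of Lemma \ref{colon}, with $i_{0}$ chosen so that
$T_{0}^{\prime}$ contains the elements $[w,b_{l}]$ and the elements which are
congruent to 0 by hypothesis. In this sequence $d(b_{l},w)\geq0$ for all $l$, and
$d(b_{i},w)\geq1$. Since $b_{i}$ occurs eight times in $y_{i}$, rule (D2) gives
$d(y_{i},w)\geq8$. So $w\perp y_{i}$ with respect to $T^{\prime}$, by Lemma \ref{thick}.

Returning to $T$, this says that $[w,y_{i}^{g}]\perp u$ for all $g$, and the level has
risen by at most $q^{O(1)}$. Hence $v=[w,u^{g}]$ satisfies $v\perp u$. But $v$ is a
linear combination of $q$ conjugates of $u$, so $v\perp v$ and $v\equiv0$. Thus $w\perp
u$, completing the induction.

In particular $y_{1}\perp u$, so $u\perp u$ and $u\equiv0$.
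\end{proof}

The next lemma is a version of Gauss's lemma on products of polynomials.

\begin{lemma}
\label{gauss}Let $y_{1}(t),\ldots,y_{10}(t)\in K_{0}[t]$ have degree at most $D=O(q)$. If
$(y_{1}(t),\ldots,y_{10}(t))$ is null for every $t\in F$, then
$(y_{1}(t_{1}),\ldots,y_{10}(t_{10}))$ is null for all $t_{1},\ldots,t_{10}\in F$.
\end{lemma}

\begin{proof}
Write $y_{l}(t)=\sum_{j}y_{l,j}t^{j}$. It is enough to show that each tuple
$(y_{1,j_{1}},\ldots,y_{10,j_{10}})$ is null, and we use downward induction on
$s=j_{1}+\cdots+j_{10}\leq10D$. Let $u$ be a product of conjugates of the entries of
this tuple. Form the same product with the $y_{l}(t)$, and extract the coefficient of
$t^{s}$ by interpolation. We obtain $u\equiv-\sum u^{\prime}$, where the sum has fewer
than $(D+1)^{10}$ terms, coming from the other index tuples with sum $s$.

Each $u^{\prime}$ involves a coefficient $y_{l,j}$ with $j>j_{l}$ for some $l$. So by
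(\ref{conj}), $[u,(u^{\prime})^{g}]$ is a linear combination of at most $q^{9}$ elements
$[u,y_{l,j}^{h}]$. In such an element the conjugate of $y_{l,j_{l}}$ is bracketed with a
subproduct $v$, and we replace this bracket by a linear combination of $q$ conjugates of
$v$. The resulting products belong to the tuple with $j_{l}$ replaced by $j$, which is
null by induction. Hence $u\perp u$, and $u\equiv0$.
\end{proof}

We can now prove Proposition \ref{steps}. Suppose that $[y,{}_{m}x]\equiv0$ for all
$x,y\in K_{0}$, where $2\leq m\leq q$, and let
\[
S=\{[y,{}_{m-1}x]:x,y\in K_{0}\}.
\]
We show that this implies $b\equiv0$ for all $b\in S$. The hypothesis holds at level 0
for $m=q$. So after $q-1$ such steps we have $[y,x]\equiv0$ for all $x,y$, and the
proposition follows from (T3).

Each value of the linearized $m$-Engel identity is a linear combination of $2^{m}$
elements $[y,{}_{m}x]$. So Lemma \ref{sand} gives $d(b,b)\geq2$ for all $b\in S$, as a
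formal consequence.

Let $b_{1},\ldots,b_{10}\in S$. By interpolating the elements $x$ and $y$ which define
them, we find polynomials $b_{l}(t)$ of degree at most $9m$, with all their values in
$S$, such that for $i=1,\ldots,10$ the tuple $(b_{1}(i),\ldots,b_{10}(i))$ is
$(b_{1},\ldots,b_{10})$ with its first and $i$-th entries interchanged. Set
\[
y_{i}(t)=f_{i}(b_{1}(t),\ldots,b_{10}(t)),
\]
so that $y_{i}(i)=c_{3}$ for every $i$. By Lemmas \ref{ten} and \ref{gauss}, the tuple
$(c_{3},\ldots,c_{3})$ is null. So every Lie product of 16 conjugates of $c_{3}$ is
congruent to 0, and four applications of (T3) give $c_{3}\equiv0$.

To pass from $c_{3}$ to $c_{2}$, $c_{1}$ and $c_{0}$ in turn, it remains to prove the
following. \emph{If $a$ is one of $c_{0},c_{1},c_{2}$, and $[a,z_{1},z_{2},z_{3},a]\equiv0$
for all $z_{i}\in S$, then $a\equiv0$.}

We have $d(a,a)\geq2$ by (D3). The set $S$ is $\Gamma$-invariant, so by (\ref{conj}) a Lie
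product of bounded weight with an entry in $S$ is a linear combination of $q^{O(1)}$
elements of $S$. Such products may therefore be used for the $z_{i}$. It follows that
$[a,z_{1},z_{2},z_{3},z_{4},a]$ is symmetric in $z_{1},\ldots,z_{4}\in S$, up to
congruence. By the calculation in (D1), it changes sign when their order is reversed. So
it is congruent to 0, and the same calculation gives
\begin{equation}
\lbrack\lbrack a,z_{1},z_{2}],[a,z_{3},z_{4}]]\equiv0\qquad(z_{i}\in S). \label{four}
\end{equation}
This also holds for all conjugates of $a$.

Let $w=[[a_{1},a_{2}],[a_{3},a_{4}]]$, where the $a_{l}$ are conjugates of $a$. Expand
$[w,x_{1},\ldots,x_{s}]$ by the Leibniz rule, where $s\leq3$ and $x_{i}\in K_{0}$. In each
term some $a_{l}$ is untouched, so that the term has the form $\pm\lbrack
a_{l},z_{1},z_{2}]$, while $w=\pm\lbrack a_{l},z_{3},z_{4}]$. Here each $z_{i}$ is a Lie
product of bounded weight with an entry in $S$. So (\ref{four}) gives $d(w,w)\geq3$, and
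$w\equiv0$ by Lemma \ref{thick}. Two applications of (T3) now give $a\equiv0$. This
completes the proof of Proposition \ref{steps}.

\section{The bound on the class}

Apply Proposition \ref{steps} to the radical sequence of Lemma \ref{radical}. We obtain
\[
\iota([u,y_{1},\ldots,y_{r}])\leq\kappa=M^{E^{2\rho+1}}
\]
for all homogeneous $u\in K$ and all $y_{i}\in K_{0}$. Let $K^{(j)}$ be the $j$-th term of
the derived series of $K$. An odd value of the word $[z_{1},z_{2}]$ has an even argument,
so this series satisfies the conditions of Lemma \ref{chain} with $Y=K_{0}$, $k=r$ and
$D=1$. Together with (\ref{higgins}), this gives
\[
\iota(K)\leq n^{2r}\iota(K^{(2r)})\leq n^{2r}\kappa^{2^{2qr+1}}\leq M^{2^{n^{O(1)}}}\leq N.
\]
So $x_{1}\cdots x_{N}=0$, and Theorems \ref{assoc} and \ref{main} are proved.

\section{Locally nilpotent $n$-Engel groups}

To prove Theorem \ref{groups} we may assume that $G$ is finitely generated. Finitely
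generated torsion free nilpotent groups are residually finite $p$-groups for every prime
$p$ (Gruenberg \cite{G}). So in both cases it is enough to consider a finite $n$-Engel
$p$-group $G$ with $p>N=N(n)$.

Let $L=\bigoplus_{i}\gamma_{i}(G)/\gamma_{i+1}(G)$ be the associated Lie ring.
Substituting $y_{1}\cdots y_{n}$ for $y$ in the law $[x,{}_{n}y]=1$ and taking the
multilinear part shows, in the usual way, that $L$ satisfies
\[
\sum_{\sigma\in\Sym(n)}[x,y_{1\sigma},\ldots,y_{n\sigma}]=0.
\]
As $p>n$, the algebra $L/pL$ is $n$-Engel, and it has class at most $N$ by Theorem
\ref{main}. So the finite abelian $p$-group $\gamma_{N+1}(G)/\gamma_{N+2}(G)$ is
$p$-divisible, and hence trivial. Since $G$ is nilpotent, $\gamma_{N+1}(G)=1$.

\end{document}
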